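# On the Rate of Convergence of the Least Squares Index Estimator under a Monotone Link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study least squares estimation in the single index model with an unknown nondecreasing link. The estimator of the index is known to converge at least at the cube root rate, and it has been an open question whether it is $\sqrt n$-consistent. We show that it is not. For Gaussian regressors, sub-Gaussian errors and any smooth link with slope bounded away from zero and infinity, we prove upper and lower bounds of order $n^{-4/9}$ for its error, up to logarithmic factors, in every dimension $d\ge2$. The profile least squares statistic at the true index diverges like $n^{1/9}$. The proofs work with sums over blocks in place of entropy bounds.

**Keywords:** Block averages, isotonic least squares estimation, profile likelihood, rate of convergence, shape constraints, single index model.

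## 1. Introduction

Our object of study is the monotone single index model
$$Y_i=\psi(\alpha_0^\top X_i)+\varepsilon_i,\qquad i=1,\dots,n,\tag{1.1}$$
in which both the nondecreasing link $\psi$ and the unit vector $\alpha_0\in\mathbb R^d$, $d\ge2$, are unknown.

For smooth links, kernel methods estimate $\alpha_0$ at the parametric rate; see Ichimura (1993). These methods depend on a bandwidth. Monotonicity makes it possible to do without one. The least squares estimator (LSE) is given by
$$\widehat\alpha_n\in\arg\min_{\|\alpha\|=1}Q(\alpha),\qquad Q(\alpha)=\min_{g\text{ nondecreasing}}\sum_{i=1}^n\big(Y_i-g(\alpha^\top X_i)\big)^2.\tag{1.2}$$
For fixed $\alpha$, the inner minimizer is an isotonic regression. Writing $\mathrm{Av}_Y(B)$ for the mean response of the observations in $B$, it satisfies
$$\widehat g_\alpha(\alpha^\top X_i)=\max_{a<\alpha^\top X_i}\ \min_{b\ge\alpha^\top X_i}\mathrm{Av}_Y\big(\{x:\ a<\alpha^\top x\le b\}\big);\tag{1.3}$$
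see Robertson, Wright and Dykstra (1988, Theorem 1.4.4).

Estimators of this type go back to Cosslett (1983), who proved consistency of the maximum likelihood estimator in the binary choice model. For the related current status regression model, Murphy, van der Vaart and Wellner (1999) obtained the rate $n^{-1/3}$, and reached $n^{-1/2}$ after adding a penalty. For the LSE (1.2), Balabdaoui, Durot and Jankowski (2019) proved the rate $n^{-1/3}$, up to a logarithmic factor for unbounded regressors. This is the best bound we know of.

The parametric rate can be recovered by changing the procedure or the model. Groeneboom and Hendrickx (2018) and Balabdaoui, Groeneboom and Hendrickx (2019) replace the minimization by a score equation. Kuchibhotla, Patra and Sen (2023) assume a convex Lipschitz link. Whether the minimizer (1.2) is itself $\sqrt n$-consistent has remained open; see the discussion in Balabdaoui and Groeneboom (2021). One obstacle is that entropy bounds for monotone ridge functions treat link and index together, and so give the index the rate of the link.

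Fokianos, Leucht and Neumann (2017) met an entropy obstacle in multivariate isotonic regression. They removed it by restricting the max–min formula to rectangles. The fit in a grid cell is then controlled by averages over blocks that contain a neighboring cell, and the contributions of the cells are added by telescoping the increments of a monotone function. Similar block and telescoping steps appear in our treatment of (1.1), where the blocks in (1.3) are slabs. We show that the part of $Q$ due to fitting the link is a sum of about $n^{1/3}$ local terms, whose dependence on $\alpha$ can be followed term by term.

In this way we answer the question in the negative and identify the exponent. For Gaussian regressors, Theorem 3.1 gives
$$\|\widehat\alpha_n-\alpha_0\|=n^{-4/9}\quad\text{up to logarithmic factors.}$$
Three ideas are borrowed. The near independence of distant parts of an isotonic fit underlies the limit theorems of Groeneboom, Hooghiemstra and Lopuhaä (1999) and Durot (2002). Our lower bound for fluctuations uses the coupling method of Chatterjee (2019). The final balance between a rough process and a parabola is that of Kim and Pollard (1990).

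Section 2 describes how the isotonic fit reacts to a rotation of the index. Section 3 derives the rate of the LSE. Section 4 contains the proofs, followed by the auxiliary lemmas.

## 2. Isotonic regression under a rotation of the index

We work under the following condition.

**(A1)**

- (i) $X_1,\dots,X_n$ are independent $N(0,I_d)$ vectors, where $d\ge2$ is fixed.
- (ii) The errors are i.i.d., independent of the regressors, centered and sub-Gaussian, with variance $\sigma^2>0$.
- (iii) $\psi$ has a Lipschitz continuous derivative, and $0<c_1\le\psi'\le c_2<\infty$.

Put $L=\log n$. Positive constants $c,C,A$ depend only on $d$, $\psi$ and the error law, and may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$, uniformly in the deterministic directions and indices involved. Polynomially many such events hold simultaneously w.o.p. We write $U\prec a$, or $U=O_\prec(a)$, if $|U|\le L^Aa$ w.o.p. for some $A$.

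Directions $\alpha,\beta$ are unit vectors, $\theta(\alpha,\beta)\in[0,\pi]$ is their angle, and $t^\alpha=(\alpha^\top X_i)_{i\le n}$. Functions act on vectors coordinatewise. For $t,e\in\mathbb R^n$ and a nondecreasing function $m$, define
$$\begin{aligned}G_m(t,e)&=\|e\|^2-\min_g\|m(t)+e-g(t)\|^2\\&=\max_g\big\{2e^\top(g(t)-m(t))-\|g(t)-m(t)\|^2\big\},\end{aligned}\tag{2.1}$$
where $g$ ranges over the nondecreasing functions. This is the amount by which isotonic regression overfits the errors $e$. We abbreviate $G=G_\psi$ and set
$$R(\alpha)=G(t^\alpha,\varepsilon).$$
The field $R$ does not involve $\alpha_0$, and its law is invariant under rotations. Its size is bounded in the following lemma.

**Lemma 2.1.** *Under (A1), $0\le R(\alpha)\prec n^{1/3}$.*

What matters for the index is the size of the increments of $R$.

**Theorem 2.1.** *Let (A1) hold and let $\theta=\theta(\alpha,\beta)$.*

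*(i) For all $\alpha$ and $\beta$,*
$$R(\alpha)-R(\beta)\prec1+n^{1/3}\theta^{1/2}+n^{8/15}\theta.$$

*(ii) There is a constant $b>0$ such that, uniformly in $n^{-1/2}\le\theta\le n^{-2/5}$,*
$$P\big(|R(\alpha)-R(\beta)|\le L^{-b}n^{1/3}\theta^{1/2}\big)\longrightarrow0.$$

In the range of part (ii), the middle term dominates in part (i), so the two bounds agree up to logarithms.

The order $n^{1/3}\theta^{1/2}$ can be explained informally. The fit has about $n^{1/3}$ jumps of height $n^{-1/3}$. A rotation by $\theta$ carries about $n\theta$ observations across each jump, which changes the criterion by about $n^{-1/3}(n\theta)^{1/2}$, with a random sign. Adding $n^{1/3}$ nearly independent terms of this size gives $n^{1/3}\theta^{1/2}$.

## 3. Least squares estimation of the index

We return to (1.2). Near $\alpha_0$, the criterion is essentially a parabola minus the field $R$.

**Lemma 3.1.** *Let (A1) hold, let $\theta=\theta(\alpha,\alpha_0)$, and put $w=\psi(t^{\alpha_0})-\psi(t^\alpha)$.*

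*(i) For every $\alpha$, $\;Q(\alpha)-Q(\alpha_0)\ge cn\theta^2-O_\prec(n^{1/2})$.*

*(ii) If $\theta\le1/2$, then $\|w\|^2\asymp n\theta^2$ w.o.p., and*
$$Q(\alpha)-Q(\alpha_0)=\|w\|^2-\big(R(\alpha)-R(\alpha_0)\big)+O_\prec(n^{1/2}\theta+n\theta^3).$$

The terms $n\theta^2$ and $n^{1/3}\theta^{1/2}$ are equal at $\theta=n^{-4/9}$. This leads to our main result.

**Theorem 3.1.** *Under (A1), there is a constant $a$ such that, with probability tending to one, every minimizer $\widehat\alpha_n$ in (1.2) satisfies*
$$L^{-a}n^{-4/9}\le\|\widehat\alpha_n-\alpha_0\|\le L^an^{-4/9}$$
*and*
$$L^{-a}n^{1/9}\le Q(\alpha_0)-Q(\widehat\alpha_n)\le L^an^{1/9}.$$
*The two upper bounds hold w.o.p.*

In particular, $\sqrt n\,\|\widehat\alpha_n-\alpha_0\|\to\infty$ in probability, and the mean squared error is of order $n^{-8/9}$ up to logarithms. The result extends to any nondegenerate Gaussian law of the regressors. Indeed, the LSE is equivariant under affine changes of the regressors, and such changes act on directions by bi-Lipschitz maps.

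The theorem does not determine the power of the logarithm or a limit distribution. We make no claim about non-Gaussian regressors or binary responses.

**Example 3.1.** Suppose that the errors are normal with known variance. Then $\widehat\alpha_n$ is the maximum likelihood estimator, and $(Q(\alpha_0)-Q(\widehat\alpha_n))/\sigma^2$ is the likelihood ratio statistic for the true index. By Theorem 3.1, a test based on a fixed $\chi^2$ quantile rejects the true index with probability tending to one, even if $\psi$ is linear.

On the other hand, Gaussian integration by parts gives $E(Y_1X_1)=\alpha_0\,E\psi'(\alpha_0^\top X_1)$. Hence the direction of $\sum_iY_iX_i$ is $\sqrt n$-consistent, as observed by Brillinger (1983). The efficiency of maximum likelihood relative to this linear estimator is zero.

## 4. Proofs and Auxiliary Results

The main results are proved in Section 4.1, using the lemmas of Section 4.2. We first fix notation. We take $n$ large and normalize $\sigma=1$ and $\psi(0)=0$, which does not change the minimizers. Fix $c_0>0$ with $P(\varepsilon_1\ge c_0)>0$. The standard normal density and law are denoted by $\varphi$ and $\Phi$.

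**Standard bounds.** W.o.p., $\|X_i\|\le L$ and $|\varepsilon_i|\le L$ for all $i$. In particular, $|t_i^\alpha-t_i^\beta|\le L\,\theta(\alpha,\beta)$.

Apply Chernoff's inequality to the intervals whose endpoints are of the form $\Phi^{-1}(j/n)$. For fixed $\alpha$ it follows that, w.o.p., all intervals $J$ satisfy
$$\#\{i:t_i^\alpha\in J\}\le C\big(n\Phi(J)+L^2\big),\tag{4.1}$$
$$\#\{i:t_i^\alpha\in J,\ \varepsilon_i\ge c_0\}\ge cn\Phi(J)\quad\text{if }n\Phi(J)\ge L^2.\tag{4.2}$$

**Blocks.** A *block* is a nonempty set $B=\{i:t_i\in J\}$, where $J$ is an interval. Put
$$\kappa(t,e)=\max_B\ (\#B)^{-1/2}\Big|\sum_{i\in B}e_i\Big|.$$
There are at most $n^2$ blocks. Hence, if the $e_i$ are, given $t$, independent, centered and sub-Gaussian with a bounded parameter, then
$$\kappa(t,e)\le L\ \text{ w.o.p.},\qquad E\kappa(t,e)^2\le CL.\tag{4.3}$$
For $s,\tau\in\mathbb R$, define
$$S^\alpha(s,\tau)=\sum_{i=1}^n\big(\varepsilon_i+\psi(t_i^\alpha)-\psi(\tau)\big)\big(\mathbb 1\{t_i^\alpha>s\}-\mathbb 1\{t_i^\alpha>\tau\}\big),$$
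and $H^\alpha(\tau)=\max_sS^\alpha(s,\tau)\ge0$. Up to its sign, $S^\alpha(s,\tau)$ is a sum over the block between $s$ and $\tau$.

**Cells.** Let $K=\lfloor n^{1/3}/L\rfloor$, $\tau_k=\sqrt3\,\Phi^{-1}(k/K)$ and $J_k=(\tau_{k-1},\tau_k]$. For $2\le k\le K-1$, let $\ell_k$ be the length of $J_k$. We call $k$ *inner* if $5\le k\le K-4$, and then put $W_k=[\tau_{k-3},\tau_{k+2}]$.

The function $\lambda(p)=\varphi(\Phi^{-1}(p))$ is concave and vanishes at 0 and 1. On $[1/K,1-1/K]$ it is therefore at least $c/K$, and it changes by a factor of at most 2 over a distance $1/K$. For $\tau=\sqrt3\,\Phi^{-1}(p)$ we have $d\tau/dp=\sqrt3/\lambda(p)$ and $\varphi(\tau)=2\pi\lambda(p)^3$. Consequently, for the bounded cells,
$$\begin{gathered}c/K\le\ell_k\le C,\qquad \ell_{k+1}\asymp\ell_k,\qquad \sum_k\ell_k=\tau_{K-1}-\tau_1\le CL,\\ \varphi\asymp(K\ell_k)^{-3}\ \text{ on }J_k,\qquad n\Phi(J_k)\asymp L^3\ell_k^{-2}.\end{gathered}\tag{4.4}$$
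Cells that meet $[-5,5]$ are inner and have length at most $C/K$. Since $\lambda(p)\le Cp\sqrt{\log(1/p)}$ for $p\le1/2$, the first eight and the last eight cells satisfy $n\Phi(J_k)\le CL^4$.

### 4.1. Proofs of the main results

**Proof of Lemma 2.1.** The choice $g=\psi$ in (2.1) gives $R(\alpha)\ge0$. The upper bound follows from Lemma 4.1(ii) and (4.3), since the range of $\psi(t^\alpha)$ is at most $CL$ w.o.p. ∎

**Proof of Theorem 2.1(i).** It suffices to show that
$$R(\alpha)-R(\beta)\prec1+n^{1/3}\theta^{1/2}\qquad\text{for }\theta\le n^{-2/5}.\tag{4.5}$$
For larger $\theta$, divide the arc from $\alpha$ to $\beta$ into $\lceil\theta n^{2/5}\rceil$ equal pieces and apply (4.5) to each. This gives $O_\prec(n^{8/15}\theta)$.

Using the bisector of $\alpha$ and $\beta$, we can write
$$t_i^\alpha=T_i\cos\tfrac\theta2+Z_i\sin\tfrac\theta2,\qquad t_i^\beta=T_i\cos\tfrac\theta2-Z_i\sin\tfrac\theta2,$$
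where all $T_i,Z_i$ are independent standard normal variables.

For inner $k$ and $\tau\in J_k$, define $H_k^\alpha(\tau)$ like $H^\alpha(\tau)$, with two changes. The maximum is taken over $s\in W_k$, and the sum is restricted to those $i$ with $T_i\in J_{k-3}\cup\dots\cup J_{k+3}$. Put
$$\xi_k=2\int_{J_k}\big(H_k^\alpha(\tau)-H_k^\beta(\tau)\big)\psi'(\tau)\,d\tau.$$

W.o.p. neither change has any effect. For the first, this is Lemma 4.3(i). For the second, note that $t_i^\alpha$ and $t_i^\beta$ are within $\theta L=o(1/K)$ of $T_i$. Lemmas 4.2, 4.3(ii) and 4.4 therefore give
$$R(\alpha)-R(\beta)=\sum_{k\text{ inner}}\xi_k+O_\prec(1),\qquad |\xi_k|\le u_k:=L^A\big(\ell_k+(\theta/\ell_k)^{1/2}\big)\ \text{ w.o.p.}$$

Now condition on $T=(T_i)$. Replacing $Z$ by $-Z$ interchanges $\alpha$ and $\beta$, and so changes the sign of $\xi_k$. Hence $\xi_k\mathbb 1\{|\xi_k|\le u_k\}$ has conditional mean zero. For $k$ in one residue class modulo 7, these variables involve disjoint sets of observations and are conditionally independent. Hoeffding's inequality, applied to each class, yields $\sum_k\xi_k\prec(\sum_ku_k^2)^{1/2}$. Finally, by (4.4),
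$$\sum_k\big(\ell_k^2+\theta/\ell_k\big)\le CL+C\theta K^2.$$
This proves (4.5). ∎

**Proof of Theorem 2.1(ii).** Let $T=t^\alpha$ and $t=t^\beta=T\cos\theta+Z\sin\theta$, where $Z$ is a standard normal vector independent of $(T,\varepsilon)$. We will move some observations slightly, in a way that hardly changes the law of $Z$ but increases $R(\beta)$ substantially.

*Step 1: a Gaussian comparison.* We use the theorem of Komlós, Major and Tusnády (1976). It states that i.i.d. centered variables with unit variance and a finite moment generating function near zero can be coupled with i.i.d. standard normal ones so that the first $n$ partial sums differ by more than $C\log n+x$ with probability at most $Ce^{-cx}$.

Apply it to the errors, listed in increasing order of $T_i$. We obtain a standard normal vector $\zeta$, independent of $T$, whose partial sums in this order are w.o.p. within $L^2$ of those of $\varepsilon$. The coupling can be chosen so that $Z$ is independent of $\mathcal F=\sigma(T,\varepsilon,\zeta)$.

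Define $S^\circ$ like $S^\alpha$, with $\zeta$ in place of $\varepsilon$. By Lemma 4.4 and $\ell_k\ge c/K$, there is a constant $A_0\ge1$ such that, w.o.p., for all inner $k$,
$$\sup_{\tau\in J_k,\ s\in W_k}|S^\beta(s,\tau)-S^\circ(s,\tau)|\le\eta/2,\qquad\eta:=L^{A_0}(n\theta)^{1/2}.\tag{4.6}$$

*Step 2: most jumps move very little.* Put $r=\eta^2L^5/n=\theta L^{2A_0+5}$. Call $\tau\in[-1,1]$ *stable* if every maximizer of $S^\beta(\cdot,\tau)$ is within $r$ of every maximizer of $S^\circ(\cdot,\tau)$.

Fix $\tau\in[-1,1]$, say $\tau\in J_k$. By Lemma 4.3(i), w.o.p. all these maximizers lie in $W_k\subset[-2,2]$. By (4.6), each of them then satisfies
$$S^\circ(s,\tau)\ge\max S^\circ(\cdot,\tau)-\eta.$$
Given $T$, the function $S^\circ(\cdot,\tau)$ is, up to an additive term not depending on $s$, a Gaussian random walk with deterministic drift, indexed by $\#\{i:T_i\le s\}$. By Lemma 4.5, with probability $1-O(L^{-1/2})$, fewer than $4\eta^2L^4$ of the $T_i$ lie between any two such points $s$. By (4.2), every subinterval of $[-2,2]$ of length $r$ contains at least $c\eta^2L^5$ of the $T_i$.

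So $\tau$ is stable with probability $1-O(L^{-1/2})$, uniformly in $\tau$. By Fubini's theorem and Markov's inequality, the set of stable $\tau$ has Lebesgue measure at least 1 with probability tending to one.

*Step 3: there are few jumps.* Let $\widehat v$ be the isotonic regression of $\psi(T)+\zeta$ on $T$. Let $\mathcal T$ contain the largest $T_i$ of each level set of $\widehat v$. By Lemmas 4.2 and 4.3(i), w.o.p. $\mathcal T$ contains a maximizer of $S^\circ(\cdot,\tau)$ for almost every $\tau\in[-1,1]$.

For standard normal errors, the expected number of distinct values of an isotonic regression equals $E\,\zeta^\top(\widehat v-\psi(T))$; see Meyer and Woodroofe (2000). Since $\widehat v$ is a projection onto a convex set containing $\psi(T)$, we have
$$\|\widehat v-\psi(T)\|^2\le\zeta^\top(\widehat v-\psi(T)),$$
and therefore $\zeta^\top(\widehat v-\psi(T))\le G(T,\zeta)$. Lemma 4.1(ii) and (4.3) give $E\#\mathcal T\le Cn^{1/3}L^2$. Hence $\#\mathcal T\le n^{1/3}L^3$ with probability tending to one.

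Define the $\mathcal F$-measurable set
$$I=\{i:\ \varepsilon_i\ge c_0,\ |T_i|\le2,\ \operatorname{dist}(T_i,\mathcal T)\le2r\}.$$
By (4.1), $\#I\le N:=n^{4/3}rL^4$ with probability tending to one. When this inequality fails, redefine $I=\emptyset$. Put
$$\gamma=L^{-1}N^{-1/2},\qquad\rho=\gamma\sin\theta,\qquad Z^{(j)}=Z+j\gamma\mathbb 1_I.$$
Since $n^{-1/2}\le\theta\le n^{-2/5}$, we have
$$n\rho\asymp L^{-A_0-11/2}\,n^{1/3}\theta^{1/2}\gg L^2,\qquad LN=o(n).\tag{4.7}$$

*Step 4: the shift increases the gain.* Let $F(z)=G(T\cos\theta+z\sin\theta,\varepsilon)$, so that $F(Z)=R(\beta)$. We claim that, with probability tending to one,
$$F(Z^{(1)})-F(Z)\ge\Delta:=cn\rho.\tag{4.8}$$

Let $\widehat g$ be the isotonic regression of $\psi(t)+\varepsilon$ on $t$, extended to $\mathbb R$ as a left-continuous step function. Put $h=\widehat g-\psi$. By Lemmas 4.2 and 4.3(i), for almost every $\tau\in[-4,4]$,
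$$\{x:\widehat g(x)>\psi(\tau)\}=(s(\tau),\infty),$$
where $s(\tau)$ maximizes $S^\beta(\cdot,\tau)$ and $|s(\tau)-\tau|\le C/K$. It follows that $|h|\le C/K\le c_0/2$ on $[-3,3]$. This interval contains $t_i$ and $t_i+\rho$ for all $i\in I$.

Passing from $Z$ to $Z^{(1)}$ replaces $t_i$ by $t_i+\rho$ for $i\in I$. Using $\widehat g$ as a candidate in (2.1) for the shifted design, we obtain
$$\begin{aligned}F(Z^{(1)})-F(Z)&\ge\sum_{i\in I}\big(h(t_i+\rho)-h(t_i)\big)\big(2\varepsilon_i-h(t_i)-h(t_i+\rho)\big)\\&\ge c_0\sum_{i\in I}\big(\widehat g(t_i+\rho)-\widehat g(t_i)\big)-3c_2L\rho N.\end{aligned}\tag{4.9}$$
The second inequality holds because the second factor in each summand lies in $[c_0,3L]$ and $\widehat g$ is nondecreasing.

We add the increments of $\widehat g$ level by level:
$$\sum_{i\in I}\big(\widehat g(t_i+\rho)-\widehat g(t_i)\big)\ge c_1\int_{\tau\text{ stable}}\#\{i\in I:\ s(\tau)-\rho<t_i\le s(\tau)\}\,d\tau.$$
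For almost every stable $\tau$, the point $s(\tau)$ is within $r$ of $\mathcal T$. Moreover, $\rho+\theta L\le r$. Hence every $i$ with $\varepsilon_i\ge c_0$ and $s(\tau)-\rho<t_i\le s(\tau)$ belongs to $I$. By (4.2) and (4.7), there are at least $cn\rho$ such indices. The last term in (4.9) is $o(n\rho)$ by (4.7), so Step 2 yields (4.8).

*Step 5: conclusion.* Fix an integer $M$. Given $\mathcal F$, the total variation distance between the laws of $Z^{(j)}$ and $Z$ is at most $j\gamma\sqrt{\#I}\le j/L$. Thus (4.8) also holds, with probability tending to one, for each pair $Z^{(j)},Z^{(j+1)}$ with $j<M$. On that event, at most one of the numbers $F(Z^{(0)}),\dots,F(Z^{(M)})$ is within $\Delta/3$ of $R(\alpha)$.

Put $p_n=P(|R(\beta)-R(\alpha)|\le\Delta/3)$. Since $R(\alpha)$ is $\mathcal F$-measurable, each $F(Z^{(j)})$ is within $\Delta/3$ of $R(\alpha)$ with probability at least $p_n-M/L$. Therefore
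$$(M+1)(p_n-M/L)\le1+o(1).$$
As $M$ is arbitrary, $p_n\to0$. All bounds were uniform in $\theta$, and by (4.7) the assertion holds with $b=A_0+6$. ∎

**Proof of Lemma 3.1.** Put $T=t^\alpha$ and write $t^{\alpha_0}=T\cos\theta+Z\sin\theta$, with $Z$ standard normal and independent of $T$. Define
$$\psi_\theta(x)=E\psi(x\cos\theta+Z_1\sin\theta),\qquad\widetilde w=\psi(t^{\alpha_0})-\psi_\theta(T).$$
Given $T$, the $\widetilde w_i$ are independent and centered. Each is a $(c_2\sin\theta)$-Lipschitz function of $Z_i$, and hence sub-Gaussian with this parameter. Also, $E\widetilde w_i^2\ge c_1^2\sin^2\theta$.

(i) We have $Y=\psi_\theta(T)+e$ with $e=\varepsilon+\widetilde w$. By Bernstein's inequality,
$$\|e\|^2\ge\|\varepsilon\|^2+c_1^2n\sin^2\theta-O_\prec(n^{1/2}).$$
Note also that $Q(\alpha_0)\le\|\varepsilon\|^2$.

If $\theta\le\pi/2$, then $\psi_\theta$ is nondecreasing and $c_2$-Lipschitz. Lemma 4.1(ii) and (4.3) give
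$$Q(\alpha)=\|e\|^2-G_{\psi_\theta}(T,e)\ge\|e\|^2-O_\prec(n^{1/3}),$$
and the assertion follows.

If $\theta>\pi/2$, then $g-\psi_\theta$ increases with slope at least $c_1|\cos\theta|$ for every nondecreasing $g$. Hence $v=g(T)-\psi_\theta(T)$ satisfies, w.o.p. and for all $g$,
$$\|v\|^2\ge c_1^2\cos^2\theta\sum_i(T_i-\overline T)^2\ge\tfrac12c_1^2n\cos^2\theta.$$
By Lemma 4.1(i),
$$\|Y-g(T)\|^2=\|e-v\|^2\ge\|e\|^2+\tfrac12\|v\|^2-8L\kappa(T,e)^2.$$
Thus $Q(\alpha)\ge\|\varepsilon\|^2+cn-O_\prec(n^{1/2})$, as required.

(ii) We may assume $\theta>0$. Since $|w_i|\asymp|(\alpha-\alpha_0)^\top X_i|$, concentration of the $\chi^2$ law gives $\|w\|^2\asymp n\theta^2$ w.o.p. It follows that $\varepsilon^\top w\prec n^{1/2}\theta$. Write $G(\cdot)=G(T,\cdot)$. By (2.1),
$$Q(\alpha)=\|\varepsilon+w\|^2-G(\varepsilon+w),\qquad Q(\alpha_0)=\|\varepsilon\|^2-R(\alpha_0).$$
It remains to compare $G(\varepsilon+w)$ with $G(\varepsilon)=R(\alpha)$.

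The function $G$ is convex, and $0\le G(x)\le\|x\|^2$. Moreover, $G(sx)\le s^2G(x)$ for $s\ge1$, because the vectors $g(T)-\psi(T)$ form a convex set containing zero. Hence
$$G(x+y)\le(1-\theta)^{-1}G(x)+\theta G(y/\theta).$$
Applying this to $(x,y)=(\varepsilon,w)$ and to $(x,y)=(\varepsilon+w,-w)$ yields
$$|G(\varepsilon+w)-G(\varepsilon)|\le\theta\big(2G(\varepsilon)+G(w/\theta)+G(-w/\theta)\big).\tag{4.10}$$
Now $w=\widetilde w+\overline w$ with $\overline w=\psi_\theta(T)-\psi(T)$. Since $\psi'$ is bounded and Lipschitz, $|\overline w_i|\le C\theta^2(1+|T_i|)$. Convexity, Lemma 4.1(ii) and (4.3) give
$$G(\pm w/\theta)\le\tfrac12G(\pm2\widetilde w/\theta)+2\|\overline w\|^2/\theta^2\prec n^{1/3}+n\theta^2.$$
By Lemma 2.1, the right side of (4.10) is therefore $O_\prec(n^{1/3}\theta+n\theta^3)$. ∎

**Proof of Theorem 3.1.** Apply Theorem 2.1(i) and Lemma 3.1 at all points of a deterministic $n^{-3}$-net of the sphere of polynomial size. Lemma 4.6 extends the resulting bounds to all directions. Thus there is a constant $A_1\ge1$ such that the following holds w.o.p. for all $\alpha$, with $\theta=\theta(\alpha,\alpha_0)$. If $\theta>n^{-1/5}$, then $Q(\alpha)>Q(\alpha_0)$. If $\theta\le n^{-1/5}$, then
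$$Q(\alpha)-Q(\alpha_0)\ge cn\theta^2-L^{A_1}\big(1+n^{1/3}\theta^{1/2}+n^{8/15}\theta\big).\tag{4.11}$$

The right side is positive for $\theta\ge L^{A_1}n^{-4/9}$. For smaller $\theta$, it is at least $-3L^{3A_1/2}n^{1/9}$. This proves the two upper bounds.

For the lower bounds, take $b$ from Theorem 2.1(ii) and put
$$\delta=L^{-b}n^{-4/9},\qquad\omega=L^{-b}n^{1/3}\delta^{1/2}=L^{-3b/2}n^{1/9}.$$
For $j\in\mathbb Z$, let $\alpha_j$ be obtained by rotating $\alpha_0$ through the angle $j\delta$ along a fixed great circle. Fix an integer $M$ and consider the events
$$E_j=\{R(\alpha_j)\ge R(\alpha_i)-\omega\ \text{ whenever }|i-j|\le M\}.$$
By rotation invariance, they all have the same probability. For $0\le i<j\le M$, the event $E_i\cap E_j$ implies $|R(\alpha_i)-R(\alpha_j)|\le\omega$. By Theorem 2.1(ii), its probability tends to zero. Bonferroni's inequality gives
$$(M+1)P(E_0)\le1+o(1).$$

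Outside $E_0$, there is an $i$ with $|i|\le M$ and $R(\alpha_i)>R(\alpha_0)+\omega$. Since $n\delta^2=o(\omega)$, Lemma 3.1(ii) shows that, apart from an event of vanishing probability,
$$\min_\alpha Q(\alpha)\le Q(\alpha_i)\le Q(\alpha_0)-\omega/2.$$
On the other hand, (4.11) gives $Q(\alpha)\ge Q(\alpha_0)-\omega/4$ for all $\alpha$ with $\theta\le L^{-2A_1-3b-2}n^{-4/9}$. No such $\alpha$ can be a minimizer.

Both lower bounds thus hold with probability at least $1-1/(M+1)-o(1)$, with an exponent $a$ that does not depend on $M$. Letting $M\to\infty$ completes the proof. ∎

### 4.2. Some auxiliary results

The first lemma replaces an entropy bound by block sums and telescoping. Risk bounds of this kind are classical; see Zhang (2002).

**Lemma 4.1.** *Let $n\ge3$, let $t$ have distinct entries, and put $\kappa=\kappa(t,e)$.*

*(i) If $v=g(t)$ with $g$ nondecreasing, then every block $B$ satisfies*
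$$\Big|\sum_{i\in B}e_iv_i\Big|\le2\kappa L^{1/2}\Big(\sum_{i\in B}v_i^2\Big)^{1/2}.$$

*(ii) If $m$ is nondecreasing and $V=\max_im(t_i)-\min_im(t_i)$, then*
$$G_m(t,e)\le Cn^{1/3}L(\kappa+V)^2.$$

*Proof.* (i) Let $v_{(1)}\ge v_{(2)}\ge\dots$ be the positive values of $v$ on $B$. Each set $\{i\in B:v_i>u\}$ is empty or a block. Therefore
$$\Big|\sum_{i\in B}e_i(v_i)_+\Big|\le\kappa\int_0^\infty\big(\#\{i\in B:v_i>u\}\big)^{1/2}du=\kappa\sum_jv_{(j)}\big(\sqrt j-\sqrt{j-1}\big).$$
By the Cauchy–Schwarz inequality, the last sum is at most $(1+L)^{1/2}(\sum_jv_{(j)}^2)^{1/2}$. Treat the negative part in the same way and add the two bounds.

(ii) Divide the ordered sample into at most $\lceil n^{1/3}\rceil$ blocks, each of size at most $\lceil n^{2/3}\rceil$. Let $m_B$ and $V_B$ be the minimum and the range of $m(t)$ on $B$, and let $\|\cdot\|_B$ be the Euclidean norm on $B$. For $h=g(t)-m(t)$, apply (i) to $g(t)-m_B$ and to $m(t)-m_B$. This gives
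$$\begin{aligned}2\sum_{i\in B}e_ih_i-\|h\|_B^2&\le4\kappa L^{1/2}\big(\|h\|_B+2V_B\sqrt{\#B}\big)-\|h\|_B^2\\&\le4\kappa^2L+8\kappa L^{1/2}V_B\sqrt{\#B}.\end{aligned}$$
Now sum over the blocks. The ranges telescope, so that $\sum_BV_B\le V$. ∎

The next lemma is the level set form of (1.3).

**Lemma 4.2.** *We have*
$$R(\alpha)=2\int H^\alpha(\tau)\psi'(\tau)\,d\tau.$$
*If $\widehat g$ attains the maximum defining $R(\alpha)$, then for almost every $\tau$ the set $\{i:\widehat g(t_i^\alpha)>\psi(\tau)\}$ equals $\{i:t_i^\alpha>s\}$ for a maximizer $s$ of $S^\alpha(\cdot,\tau)$.*

*Proof.* Write $t=t^\alpha$ and $y=\psi(t)+\varepsilon$. For any nondecreasing $g$, the expression maximized in (2.1) equals
$$2\int\sum_i(y_i-u)\big(\mathbb 1\{g(t_i)>u\}-\mathbb 1\{\psi(t_i)>u\}\big)\,du.$$
At $u=\psi(\tau)$, the integrand is at most $H^\alpha(\tau)$. Both assertions follow if some $g$ gives equality for almost every $u$.

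Among the nested sets $U=\{i:t_i>s\}$, let $U(u)$ be the smallest maximizer of $\sum_{i\in U}(y_i-u)$. Suppose that $u_1<u_2$ and $U(u_1)\subsetneq U(u_2)$. On the difference of these sets we would have $\sum(y_i-u_2)>0\ge\sum(y_i-u_1)$, which is impossible. Hence $U(u)$ decreases in $u$, and $g(t_i)=\sup\{u:i\in U(u)\}$ has the required property. ∎

We next localize the fit, by a block argument similar to that of Fokianos, Leucht and Neumann (2017).

**Lemma 4.3.** *Let (A1) hold and fix $\alpha$.*

*(i) W.o.p., $S^\alpha(s,\tau)<0$ for all inner $k$, all $\tau\in[\tau_{k-1},\tau_k]$ and all $s\notin W_k$.*

*(ii) The integral of $H^\alpha$ over the complement of $(\tau_4,\tau_{K-4}]$ is $O_\prec(1)$.*

*Proof.* Write $t=t^\alpha$, $S=S^\alpha$ and $y=\psi(t)+\varepsilon$. By (4.1), (4.2) and (4.4), w.o.p. each bounded cell $J_j$ contains $\asymp L^3\ell_j^{-2}$ of the $t_i$.

(i) Let $s>\tau_{k+2}$. The block $B=\{i:\tau<t_i\le s\}$ contains all observations of $J_{k+2}$, so $\#B\ge cL^3\ell_k^{-2}$. Neighboring cells have comparable counts. Hence at least $c\#B$ members of $B$ lie beyond $\tau_{k+1}$, and for these $\psi(t_i)-\psi(\tau)\ge c\ell_k$. For the other members, this difference is nonnegative. By (4.3),
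$$S(s,\tau)\le L\sqrt{\#B}-c\ell_k\#B\le\sqrt{\#B}\,\big(L-cL^{3/2}\big)<0.$$
The case $s<\tau_{k-3}$ is symmetric.

(ii) Let $\tau>\tau_{K-4}$ and $s<\tau_{K-7}$. By (i),
$$S(s,\tau)-S(\tau_{K-4},\tau)=\sum_{i:\ s<t_i\le\tau_{K-4}}\big(y_i-\psi(\tau)\big)\le S(s,\tau_{K-4})<0.$$
So the maximum over $s$ is attained in $[\tau_{K-7},\infty)$. The terms involving $\psi$ contribute a nonpositive amount to $S$. It follows that
$$H^\alpha(\tau)\le\sum_{i:\ t_i>\tau_{K-7}}|\varepsilon_i|\prec1,$$
because the last eight cells contain $O_\prec(1)$ observations.

Furthermore, $H^\alpha(\tau)=0$ as soon as $\tau>\max_it_i$ and $\psi(\tau)>\max_iy_i$. W.o.p. this is the case for all $\tau\ge CL$. The region $\tau\le\tau_4$ is treated symmetrically. ∎

**Lemma 4.4.** *Let (A1) hold and let $\theta=\theta(\alpha,\beta)\le n^{-2/5}$. Then, for inner $k$,*
$$\sup_{\tau\in J_k,\ s\in W_k}|S^\alpha(s,\tau)-S^\beta(s,\tau)|\prec1+(\theta/\ell_k^3)^{1/2}.$$

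*Proof.* Put $a_i(s)=\mathbb 1\{t_i^\alpha>s\}-\mathbb 1\{t_i^\beta>s\}$. The difference equals
$$\begin{aligned}&\sum_i\varepsilon_i\big(a_i(s)-a_i(\tau)\big)+\sum_i\big(\psi(t_i^\alpha)-\psi(\tau)\big)\big(a_i(s)-a_i(\tau)\big)\\&\qquad+\sum_i\big(\psi(t_i^\alpha)-\psi(t_i^\beta)\big)\big(\mathbb 1\{t_i^\beta>s\}-\mathbb 1\{t_i^\beta>\tau\}\big).\end{aligned}$$
W.o.p., $a_i(s)\ne0$ implies $|t_i^\alpha-s|\le\theta L=o(1/K)$. By (4.1) and (4.4), the number of such $i$ is $O_\prec(\nu)$, uniformly in $s\in W_k$, where $\nu=1+\theta/\ell_k^3$.

Given the regressors, the vector $a(s)$ takes at most $2n+1$ values. A sub-Gaussian tail bound and a union bound show that the first sum is $O_\prec(\nu^{1/2})$.

In the second sum, every nonzero term is at most $C\ell_k$ in absolute value. This sum is therefore $O_\prec(\ell_k\nu)=O_\prec(1+\theta/\ell_k^2)$.

The third sum has $O_\prec(\ell_k^{-2})$ nonzero terms, each at most $c_2\theta L$ in absolute value, so it is $O_\prec(\theta/\ell_k^2)$.

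All these bounds are uniform in $s$ and $\tau$. Since $\theta\le\ell_k$, we have $\theta/\ell_k^2\le(\theta/\ell_k^3)^{1/2}$, and the lemma follows. ∎

The following lemma says that the near maximizers of a Gaussian random walk are close to each other, whatever the drift.

**Lemma 4.5.** *Let $\zeta$ be a standard normal vector in $\mathbb R^n$, let $\mu_0,\dots,\mu_n$ be real numbers, and let $\eta\ge1$. Put $U_j=\mu_j+\sum_{i>j}\zeta_i$. With probability at least $1-CL^{-1/2}$, any two indices $j$ with $U_j\ge\max_iU_i-\eta$ differ by less than $4\eta^2L^4$.*

*Proof.* Let $q=\lceil\eta^2L^3\rceil$ and $\ell=q\lceil L\rceil\le4\eta^2L^4$. Partition $\mathbb Z$ into intervals of $\ell$ consecutive integers. The *core* of an interval is obtained by removing $q$ integers at each end. Averaging over the $\ell$ translates of the partition, we find a deterministic translate for which the maximizer of $U$ lies in a core with probability at least $1-2/L$.

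For an interval $B$ of this partition, let $E_B$ be the set of $\zeta$ for which the maximizer lies in the core of $B$. Let $F_B$ be the set of $\zeta$ for which all $j$ with $U_j\ge\max_iU_i-\eta$ lie in $B$. Define
$$f(j)=2\eta\min\{1,\operatorname{dist}(j,\mathbb Z\setminus B)/q\},\qquad v_i=f(i-1)-f(i).$$
Replacing $\zeta$ by $\zeta+v$ adds $f(j)-f(n)$ to $U_j$. The function $f$ takes its maximal value $2\eta$ on the core and vanishes outside $B$. Hence $E_B+v\subset F_B$. Also, $\|v\|^2\le8\eta^2/q\le8L^{-3}$.

By a Gaussian change of measure, and since $P(|v^\top\zeta|>L\|v\|)\le2e^{-L^2/2}$,
$$P(F_B)\ge E\Big[\mathbb 1_{E_B}(\zeta)\,e^{-v^\top\zeta-\|v\|^2/2}\Big]\ge\big(1-CL^{-1/2}\big)\big(P(E_B)-2e^{-L^2/2}\big).$$
The sets $F_B$ are disjoint. Summing over the at most $n+1$ intervals that meet $\{0,\dots,n\}$ proves the lemma. ∎

**Lemma 4.6.** *Under (A1), w.o.p. $|Q(\alpha)-Q(\beta)|\le CL^3$ for all unit vectors $\alpha,\beta$ with $\|\alpha-\beta\|\le n^{-3}$.*

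*Proof.* We first show that, w.o.p., every slab $\{x:|\alpha^\top x-s|\le n^{-2}\}$ contains at most $L$ regressors. Within the ball of radius $L$, each such slab is contained in a slab of twice the width from a deterministic family of polynomial size. A fixed slab of this family contains more than $L$ regressors with probability at most $(4/n)^L$. A union bound proves the claim.

Let $y^*=\max_i|Y_i|$, which is at most $CL$ w.o.p. Let $g$ attain $Q(\alpha)$; we may assume that $|g|\le y^*$. Each set $\{g>u\}$ is a half-line, the empty set or $\mathbb R$. Moreover, $|t_i^\alpha-t_i^\beta|\le n^{-2}$. Hence $\mathbb 1\{g(t_i^\alpha)>u\}$ and $\mathbb 1\{g(t_i^\beta)>u\}$ differ for at most $L$ indices $i$. Integration over $u\in[-y^*,y^*]$ gives
$$\sum_i|g(t_i^\alpha)-g(t_i^\beta)|\le2y^*L.$$
Therefore $Q(\beta)\le Q(\alpha)+8(y^*)^2L$. Interchanging $\alpha$ and $\beta$ completes the proof. ∎
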